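\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\def\bew{\par\noindent{\em Proof: }}
\def\gen#1{\langle #1\rangle}
\def\E{\mathbb E}
\def\HH{\mathbf H}
\def\II{\mathbf I}

\begin{document}

\title{Approximately normal sets and their Lie models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{approximate subgroup; Lie model; Freiman's theorem; entropy}

\begin{abstract}
If a finite subset $A$ of an arbitrary group satisfies $|AgA|\le K|A|$ for all
$g$, then $K^{O(\log\log K)}$ translates of a normal convex coset progression
of rank $O(\log K)$ and size at most $K^{O(\log\log K)}|A|$ cover $A$. A normal
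definably amenable $K$-approximate subgroup has a definable Lie model with the
same bounds.
\end{abstract}

\maketitle

\section*{Introduction}

A symmetric subset $A\ni1$ of a group is a {\em $K$-approximate subgroup} when
$K$ left translates of $A$ cover $A^2$. The theory of these sets rests on a
principle of Hrushovski \cite{H12}: in the presence of a suitable measure, $A$
is commensurable with the preimage of a neighbourhood of the identity in a Lie
group. Breuillard, Green and Tao \cite{BGT} deduced from it the classification
of finite approximate groups. Massicot and Wagner \cite{MW} showed that a left
invariant measure on the definable sets suffices, and that the model is then
definable in the given language. Their conjecture that no measure is needed was
refuted in \cite{HKP}; the correct general statement involves
quasi-homomorphisms \cite{H20}.

\smallskip

There remains the question of how many translates it costs to pass from $A$ to
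its model. The proof in \cite{BGT} gives no bound, although bounds are known in
residually nilpotent and in linear groups \cite{To,EMPS}. Even for its first
step, the lemma of Sanders \cite{S10} on which \cite{MW} is based, the method of
Croot and Sisask \cite{CS} loses a factor $K^{O(\log K)}$. In abelian groups
much more is known. Gowers, Green, Manners and Tao \cite{GGMT1,GGMT2} obtained
polynomial bounds for bounded exponent. Raghavan \cite{Ra}, with an improvement
due to Yip, obtained $K^{O(\log\log K)}$ translates of a convex coset progression
of rank $O(\log K\log\log K)$ in general. These arguments use commutativity in an
essential way. We show that it can be replaced by a condition on the set alone,
with no assumption on the group.

\subsection*{Approximate normality}

The condition is that $|AgA|\le K|A|$ for every $g\in G$, that is, the product
of $A$ with each of its conjugates is small. It holds for sets of doubling $K$
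which are invariant under conjugation, and for $K_1$-approximate subgroups whose
conjugates are covered by $K/K_1$ left translates of the original. It is the
finitary form of the hypothesis in Schlichting's theorem (see \cite{Zo}), and it
underlies the study of products of conjugates in simple groups
\cite{GPSS,GLPS,Li}.

A {\em convex progression of rank $r$} in an abelian group is a homomorphic
image of the set of points of a lattice in $\mathbb R^r$ which lie in a symmetric
convex body.

\begin{theorem}\label{main}
Let $G$ be any group and $A\subseteq G$ a finite non-empty set with
$|AgA|\le K|A|$ for all $g\in G$. There are a finite normal subgroup $H$ of $G$
and a finite symmetric set $B=BH$, invariant under conjugation, such that for
some $M=K^{O(\log\log K)}$:
\begin{enumerate}
\item $M$ left translates of $B$ cover $A$, and $|B|\le M|A|$;
\item $\gen B/H$ is abelian, and $B/H$ is a convex progression of rank
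$r=O(\log K)$;
\item $B$ contains a coset progression
$\{x_1^{n_1}\cdots x_r^{n_r}:|n_i|\le N_i\}H$, and is covered by $M$ left
translates of it.
\end{enumerate}
\end{theorem}

Conversely, (1) and (2) imply $|AgA|\le5^rM^3|A|$ for all $g$. So the theorem
characterizes approximately normal sets, up to a factor $\log\log K$ in the
exponent. For progressions as in (3), the examples of Lovett and Regev \cite{LR}
show that polynomial bounds fail already in $\mathbb Z^n$. Removing the factor
$\log\log K$ from (1) would prove the polynomial Freiman--Ruzsa conjecture over
$\mathbb Z$.

\smallskip

In finite simple groups, polynomial growth estimates for products of conjugates
are known \cite{LS,GLPS,Li}. They rely on the classification of these groups.
Theorem \ref{main} does not, and it treats all groups at once.

\subsection*{Lie models}

For infinite sets the model need not be abelian, as small balls in compact Lie
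groups show. Given a unitary representation $\pi$, we put
\[B(\rho)=\{x:\|\pi(x)-1\|\le\rho\},\]
where the norm is the operator norm. Definable amenability and
type-definability are understood as in \cite{MW}, in an $\omega^+$-saturated
structure.

\begin{theorem}\label{lie}
Let $A$ be a definably amenable $K$-approximate subgroup which is invariant
under conjugation by $\gen A$. Then $\gen A$ has a unitary representation $\pi$
such that for some $M=K^{O(\log\log K)}$:
\begin{enumerate}
\item in the norm topology, the image of $\pi$ is a Lie group of dimension
$O(\log K)$, whose compact subsets have type-definable preimages;
\item $M$ left translates of $B((\log K)^{-4})$ cover $A$;
\item $M$ left translates of $A$ cover $B(\frac12)$, and
$B(\frac12)\subseteq A^n$ for some $n=(\log K)^{O(1)}$.
\end{enumerate}
\end{theorem}

\subsection*{The method}

We minimize an entropy functional and compare the minimizer with its conditioned
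versions. This strategy comes from \cite{GGMT1}. Our telescoping argument is a
variant of the multidistance chain rule of \cite{GGMT2}, and the use of such
minimizers to obtain polynomial growth is due to Raghavan \cite{Ra}. The main new
point is Lemma \ref{cond}, which carries out the conditioning in a
non-commutative group. Each factor of a product is conjugated by a random element
that is revealed to us, and the conjugations caused by reordering the product are
absorbed into this randomness.

The passage from polynomial growth to Bohr sets follows Sanders, who treated
abelian groups \cite{S13} and normal subsets of monomial groups \cite{S09}. We use
a central spectral projection, which works in every group and gives control in
operator norm. The commutator argument of Bieberbach and Frobenius then applies.

\bigskip

Two remarks are in order. First, we do not obtain these bounds for approximate
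subgroups which are far from their conjugates. The invariance under all
conjugations is used in both Lemma \ref{cond} and Lemma \ref{bohr}.

Second, all implied constants are absolute. We assume throughout that $K$ exceeds
a suitable absolute constant, which is harmless, and we write $d=\log K$.

\section{An entropic version of Sanders' Theorem}

In this section and the next, $L$ is a second countable locally compact group,
and $\Gamma$ is a compact group of automorphisms of $L$ containing the inner ones.
Haar measure $|\cdot|$ on $L$ is then bi-invariant and $\Gamma$-invariant. We fix a
compact set $A\subseteq L$ of positive measure with
\[|A\,\gamma(A)|\le K|A|\qquad\text{for all }\gamma\in\Gamma,\]
and let $A^\Gamma$ be the compact set $\bigcup_\gamma\gamma(A)$. For Theorem
\ref{main} one only needs the case where $L$ is discrete, $\Gamma$ is finite, and
all random variables take finitely many values.

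\begin{fact}[Ruzsa's covering lemma]\label{ruzsa}
If $X,Y$ are compact, $|Y|>0$ and $|XY|\le N|Y|$, then at most $N$ left translates
of $YY^{-1}$ cover $X$.
\end{fact}

Let $X$ be an $L$-valued random variable with conditional density $f_\omega$ given
a random variable $\omega$. We write $\HH(X|\omega)=-\E\log f_\omega(X)$, and $\II$
denotes mutual information. Suppose $U,V$ have compact support and finite
conditional entropy, and are independent given $\omega$. Then
\begin{equation}\label{info}
\II(U;UV|\omega)=\HH(UV|\omega)-\HH(V|\omega)=\HH(U|\omega)-\HH(U|UV,\omega).
\end{equation}

\begin{definition}
An {\em ensemble} is a pair $(X,\omega)$, where $X$ takes values in $A$, the
{\em label} $\omega$ takes values in a standard Borel space, and
$\HH(X|\omega)>-\infty$. Take independent copies $(X_i,\omega_i)$, and
Haar-distributed elements $\gamma_i\in\Gamma$, independent of each other and of
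these copies. We call $\gamma_1(X_1)\cdots\gamma_n(X_n)$ the {\em $n$-fold
product}. Its label is $(\omega_i,\gamma_i)_{i\le n}$, and $h_n$ is its entropy
given this label. The {\em deficiency} of the ensemble is
$\Delta=\log|A|-h_1\ge0$.
\end{definition}

We have $h_1\le h_n\le\log|(A^\Gamma)^n|$, so all these quantities are finite. By
(\ref{info}) and the data processing inequality, the increments $h_{n+1}-h_n$ are
non-negative and non-increasing.

Applying a known automorphism does not change entropy, and Haar measure on
$\Gamma$ is invariant. Hence we still obtain $h_n$ if we omit $\gamma_1$. We also
still obtain $h_n$ if we apply further independent random automorphisms to blocks
of factors and add them to the label.

\begin{lemma}\label{cond}
For every ensemble $(X,\omega)$ and all $n,j\ge1$ there is an ensemble whose
entropies $h'_k$ satisfy
\[h'_1=h_1-(h_{j+1}-h_j)\qquad\text{and}\qquad
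h'_n\le h_n-(h_{(j+1)n}-h_{jn}).\]
\end{lemma}
\bew Let $Y$ be the $j$-fold product, with label $\theta$, and let $\alpha\in\Gamma$
be Haar-distributed. Take $(X,\omega)$, $(Y,\theta)$ and $\alpha$ independent, and
put
\[Z=X\,\alpha(Y),\qquad\omega'=(\omega,\theta,\alpha,Z).\]
By (\ref{info}), $\HH(X|\omega')=h_1-(h_{j+1}-h_j)$. So $(X,\omega')$ is an ensemble
with the required $h_1'$.

\smallskip

To estimate $h_n'$, take copies $(X_i,\omega_i)$ and $(Y_i,\theta_i)$ and
Haar-distributed $\gamma_i,\beta_i\in\Gamma$ for $i\le n$, all independent. Define
$g_0=1$ and
\[g_i=\gamma_i(X_i)\,g_{i-1}\,\beta_i(Y_i).\]
Thus $g_n=UV$, where
\[U=\gamma_n(X_n)\cdots\gamma_1(X_1),\qquad V=\beta_1(Y_1)\cdots\beta_n(Y_n).\]
Let $c_i\in\Gamma$ be the map $y\mapsto g_{i-1}yg_{i-1}^{-1}$, and put
\[\alpha_i=\gamma_i^{-1}c_i\beta_i,\qquad Z_i=X_i\,\alpha_i(Y_i),\qquad
\omega_i'=(\omega_i,\theta_i,\alpha_i,Z_i).\]
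Fix the values of all the variables $X_k,\omega_k,Y_k,\theta_k,\gamma_k$. Then
$\gamma_i^{-1}c_i$ depends only on $\beta_1,\dots,\beta_{i-1}$, so the $\alpha_i$
are again independent and Haar-distributed. It follows that the pairs
$(X_i,\omega_i')$ are independent copies of $(X,\omega')$, and are independent of
the $\gamma_i$. Therefore
\[h_n'=\HH\bigl(U\bigm|(\omega_i',\gamma_i)_{i\le n}\bigr).\]

Now $g_i=\gamma_i(Z_i)\,g_{i-1}$ and $\beta_i=c_i^{-1}\gamma_i\alpha_i$. Hence
$(\omega_i',\gamma_i)_{i\le n}$ determines both $g_n$ and
$\Omega=(\omega_i,\gamma_i,\theta_i,\beta_i)_{i\le n}$. Given $\Omega$, the variables
$U$ and $V$ are independent, and $U$, $V$, $UV$ have conditional entropies $h_n$,
$h_{jn}$, $h_{(j+1)n}$ respectively. By (\ref{info}),
\[h_n'\le\HH(U|UV,\Omega)=h_n-(h_{(j+1)n}-h_{jn}).\]\qed

\begin{proposition}\label{growth}
For every $n\ge2$ there is an ensemble with $h_n-h_1+\Delta\le4d\log_2n$.
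\end{proposition}
\bew Let $R\ge0$ be minimal with $2^{2^R}\ge n$, so that $2^R\le2\log_2n$. For
$0\le k\le R$ put $n_k=2^{2^k}$ and $\eta_k=2^{k-R}$. Let $t_k$ be the infimum,
over all ensembles, of the non-negative quantity
\[\tau_k=h_{n_k}-h_1+\eta_k\Delta.\]
The uniform distribution on $A$ has $\Delta=0$ and $h_2\le\log(K|A|)$. So
$t_0\le d$.

We claim that $t_{k+1}\le(2+\eta_k)t_k$ for $k<R$. Write $N=n_k$ and $\eta=\eta_k$,
and choose an ensemble with $\tau_k\le t_k+\epsilon$. The ensemble provided by Lemma
\ref{cond} has $\tau_k\ge t_k$, and its deficiency is larger by $h_{j+1}-h_j$.
Comparing the two gives
\[h_{(j+1)N}-h_{jN}\le(1+\eta)(h_{j+1}-h_j)+\epsilon\qquad(j\ge1).\]
Summing over $1\le j<N$, we obtain
\[h_{N^2}-h_N\le(1+\eta)(h_N-h_1)+N\epsilon.\]
So the chosen ensemble satisfies
\[\tau_{k+1}=h_{N^2}-h_1+2\eta\Delta\le(2+\eta)(h_N-h_1)+2\eta\Delta+N\epsilon
\le(2+\eta)\tau_k+N\epsilon.\]
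Letting $\epsilon\to0$ proves the claim.

As $\sum_{k<R}\eta_k<1$, it follows that $t_R\le2^Re^{1/2}d<4d\log_2n$. Since
$\eta_R=1$ and $h_n\le h_{n_R}$, we are done.\qed

\smallskip

We can now prove our substitute for Sanders' theorem. The set it produces is
invariant from the start, and for fixed $K$ its bounds are polynomial in $m$.

\begin{theorem}\label{sanders}
For every integer $m\ge1$ there are a compact symmetric $\Gamma$-invariant set
$S\ni1$ and a compact set $A'\subseteq A$ such that
\[A'A'^{-1}\subseteq S,\qquad|A'|\ge(md)^{-O(d)}|A|,\qquad|S^m|\le(md)^{O(d)}|A|.\]
Moreover $S^m\subseteq(A^\Gamma)^n(A^\Gamma)^{-n}$, where $n=\lceil(md)^3\rceil$.
\end{theorem}
\bew Put $E=4d\log_2(n+1)+1=O(d\log(md))$ and $\epsilon=E/n$. As $d$ is large,
$\epsilon\le1/(16m^2)$. By Proposition \ref{growth} there is an ensemble $(X,\omega)$
with $h_{n+1}-h_1+\Delta+1\le E$. Since the increments are non-increasing,
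$h_{n+1}-h_n\le\epsilon$.

Let $(Y,\theta)$ be an $n$-fold product, independent of $(X,\omega)$. Let $p_\theta$
be the conditional density of $Y$, and put $\xi_\theta=\sqrt{p_\theta}$. With $L$
acting on functions by left translation, define
\[\ell(t)=\bigl(\E\,\|t\xi_\theta-\xi_\theta\|_2^2\bigr)^{1/2},\qquad
S=\{t\in L:\ell(t)\le1/m\}.\]
The function $\ell$ is continuous, symmetric and subadditive. It is
$\Gamma$-invariant, because the law of the random function $p_\theta$ is. For
$t\in S^m$ we have $\ell(t)\le1$, that is,
\begin{equation}\label{half}
\E\,\langle t\xi_\theta,\xi_\theta\rangle\ge\tfrac12.
\end{equation}
In particular $S^m\subseteq(A^\Gamma)^n(A^\Gamma)^{-n}$, and $S$ is compact.

\smallskip

Write $\log_+u=\max(\log u,0)$, and let $f_\omega$ be the conditional density of $X$.
We have $\E\log(|A|f_\omega(X))=\Delta$. As $f_\omega$ is supported on $A$ and
$u\log(1/u)\le1$ for $u>0$, this gives
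\begin{equation}\label{tail}
\E\log_+(|A|f_\omega(X))\le\Delta+1\le E.
\end{equation}

Let us construct $A'$. Let $q_{\omega,\theta}$ be the conditional density of $XY$, and
put
\[\psi_\omega(x)=\E_\theta\,\bigl\|x\xi_\theta-\sqrt{q_{\omega,\theta}}\bigr\|_2^2.\]
For probability densities $p$ and $q$ one has
$\|\sqrt p-\sqrt q\|_2^2\le\int p\log(p/q)$. Hence
\[\E\,\psi_\omega(X)\le\II(X;XY|\omega,\theta)=h_{n+1}-h_n\le\epsilon.\]
By Markov's inequality and (\ref{tail}), with probability at least $\frac12$ both
$\psi_\omega(X)\le4\epsilon$ and $|A|f_\omega(X)\le e^{4E}$ hold. So for some value of
$\omega$ the compact set
\[A'=\{x\in A:\psi_\omega(x)\le4\epsilon\}\]
has measure at least $\frac12e^{-4E}|A|$. For $x,y\in A'$ the triangle inequality gives
$\ell(y^{-1}x)\le4\sqrt\epsilon\le1/m$. Since $xy^{-1}$ is conjugate to $y^{-1}x$, we
get $A'A'^{-1}\subseteq S$.

\smallskip

It remains to bound $|S^m|$. The density $p_\theta$ is an average of right translates
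of the density of the first factor of $Y$, and $u\mapsto u\log_+(|A|u)$ is convex. So
(\ref{tail}) and Jensen's inequality give $\E\log_+(|A|p_\theta(Y))\le\Delta+1$.
Therefore
\[\E\log_+\frac1{|A|p_\theta(Y)}\le\Delta+1+h_n-\log|A|=h_n-h_1+1\le E.\]
The set $T_\theta=\{y:|A|p_\theta(y)\ge e^{-64E}\}$ has measure at most $e^{64E}|A|$,
and by Markov's inequality it contains $Y$ with probability at least $\frac{63}{64}$.
Thus $\zeta_\theta=\xi_\theta1_{T_\theta}$ satisfies
$\E\|\xi_\theta-\zeta_\theta\|_2\le\frac18$. By (\ref{half}),
$\E\langle t\zeta_\theta,\zeta_\theta\rangle\ge\frac14$ for all $t\in S^m$. Integrating
over $t$ and using the Cauchy--Schwarz inequality,
\[\tfrac14|S^m|\le\E\,\|\zeta_\theta\|_1^2\le\E\,|T_\theta|\le e^{64E}|A|.\]\qed

\section{Lie models}

We shall repeatedly use that a unitary operator $u$ with $\|u^n-1\|\le1$ for all $n$
is the identity. Indeed, its spectrum must be $\{1\}$.

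\begin{lemma}\label{bohr}
Let $S\ni1$ be compact, symmetric, $\Gamma$-invariant and of positive measure. Suppose
$|S^m|\le e^D|S|$, where $D\ge1$, $0<\rho\le1$ and $m\ge100D^2/\rho$. Then $L$ has a
norm-continuous unitary representation $\pi$ such that $\|\pi(x)-1\|$ is
$\Gamma$-invariant and
\[S\subseteq B(\rho)\subseteq B(1)\subseteq S^m.\]
\end{lemma}
\bew Put $l=\lceil8D/\rho\rceil$ and $k=\lceil D\rceil+3$, so that $2kl+2\le m$. There
is $1\le j\le l$ with $|S^{j+1}|\le e^{D/l}|S^j|$. The probability density
$f=1_{S^j}/|S^j|$ then satisfies
\[\|sf-f\|_1\le2(e^{D/l}-1)\le\rho/2\qquad(s\in S).\]

Let $\lambda$ be the left regular representation of $L$. As $f$ is symmetric and
$\Gamma$-invariant, the convolution operator $F=\lambda(f)$ is self-adjoint, and it
commutes with $\lambda(L)$ and with the action of $\Gamma$. The same holds for its
spectral projection $Q$ onto $\{u:|u|\ge\frac12\}$. Let $\pi$ be the restriction of
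$\lambda$ to the range of $Q$. Then $\|\pi(x)-1\|$ is $\Gamma$-invariant, and
\[\|\pi(x)-1\|\le2\|(\lambda(x)-1)F\|\le2\|xf-f\|_1.\]
So $\pi$ is norm-continuous and $S\subseteq B(\rho)$.

The function $\varphi=F^k1_S$ is supported on $S^{kl+1}$ and has integral $|S|$. By the
Cauchy--Schwarz inequality, $\|\varphi\|_2\ge e^{-D/2}|S|^{1/2}$. Hence
\[\|(1-Q)\varphi\|_2\le2^{-k}|S|^{1/2}\le\tfrac18\|\varphi\|_2.\]
For $x\in B(1)$ we obtain
$\|x\varphi-\varphi\|_2\le\frac54\|\varphi\|_2<\sqrt2\,\|\varphi\|_2$. So the supports
of $x\varphi$ and $\varphi$ meet, and $x\in S^{2kl+2}\subseteq S^m$.\qed

\begin{theorem}\label{model}
There are a norm-continuous unitary representation $\pi$ of $L$, a compact set
$A'\subseteq A$ and $M=K^{O(\log\log K)}$ such that $\|\pi(x)-1\|$ is
$\Gamma$-invariant and
\[A'A'^{-1}\subseteq B(d^{-4}),\qquad|A'|\ge|A|/M,\qquad|B(1)|\le M|A|.\]
The set $B(1)$ is compact and contained in $(A^\Gamma)^n(A^\Gamma)^{-n}$ for some
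$n=d^{O(1)}$. In the norm topology, $\pi(L)$ is a Lie group of dimension $O(d)$,
isomorphic to $L/\ker\pi$.
\end{theorem}
\bew Apply Theorem \ref{sanders} with $m=\lceil d^7\rceil$. Since $|S|\ge|A'|$, we have
$|S^m|\le e^D|S|$ with $D=O(d\log d)$. As $d$ is large, Lemma \ref{bohr} applies with
$\rho=d^{-4}$. This proves everything but the last sentence.

The sets $B(\sigma)$ for $0<\sigma\le1$ are compact neighbourhoods of the identity, and
their intersection is $\ker\pi$. So $L/\ker\pi$ and $\pi(L)$ are isomorphic as
topological groups. This locally compact group has no small subgroups, and hence is a
Lie group by the theorem of Gleason and Yamabe. Its Lie algebra is a space of bounded
skew-adjoint operators, of dimension $r$ say.

If $v,w$ in this space have norm at most $\frac14$, the exponential series gives
\[\|e^v-e^w\|\ge(2-e^{1/4})\|v-w\|.\]
The ball of radius $\frac14$ contains at least $(16\rho)^{-r}$ points at mutual
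distance at least $4\rho$. Lifting their exponentials to $B(\frac14)$, we find as many
disjoint left translates of $B(\rho)$ inside $B(1)$. Thus
\[(d^4/16)^r\le|B(1)|/|B(\rho)|\le M^2,\]
and $r=O(d)$.\qed

\smallskip

To pass to definable sets we need two classical results.

\begin{fact}[\cite{Iw,GM}]\label{sin}
Let $L_0$ be a locally compact group.
\begin{enumerate}
\item If $L_0$ has a compact conjugation-invariant neighbourhood of the identity, then
the intersection $N$ of all such neighbourhoods is a compact normal subgroup, and
$L_0/N$ has a basis of invariant neighbourhoods of the identity.
\item If $L_0$ has such a basis and all its conjugacy classes are relatively compact,
then the inner automorphisms have compact closure in $\mathrm{Aut}(L_0)$.
\end{enumerate}
\end{fact}

\par\noindent{\em Proof of Theorem \ref{lie}: }
Let $A$ now be as in that theorem. By \cite{MW} there is a type-definable normal
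subgroup $H_0\subseteq A^4$ of bounded index in $\gen A$. With the logic topology,
$L_0=\gen A/H_0$ is locally compact and second countable, its compact subsets have
type-definable preimages, and the image $A_0$ of $A$ is compact.

Countably many translates of $A_0$ cover $L_0$, so $A_0$ has positive measure. Hence
$A_0^2$ is a compact invariant neighbourhood of the identity. Take $N\subseteq A_0^2$
as in Fact \ref{sin}(1), put $L=L_0/N$, and let $\bar A$ be the image of $A$ in $L$.
The kernel of $\gen A\to L$ lies in $A^6$.

The group $L$ is the union of the compact invariant sets $\bar A^n$. By Fact
\ref{sin}(2), the closure $\Gamma$ of its inner automorphisms is compact. It preserves
$\bar A$, and $|\bar A^2|\le K|\bar A|$. So Theorem \ref{model} applies to $\bar A$.

Working in $L$, Fact \ref{ruzsa} shows that $KM$ left translates of
$A'A'^{-1}\subseteq B(d^{-4})$ cover $\bar A$. Consequently
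\[|B(\tfrac12)\bar A|=|\bar AB(\tfrac12)|\le KM|B(1)|\le KM^2|\bar A|,\]
and $KM^2$ left translates of $\bar A^2$ cover $B(\frac12)$. The preimage of $\bar A^2$
lies in $A^8$, which is covered by $K^7$ left translates of $A$. Pulling $\pi$ back to
$\gen A$ now gives (2) and (3). As $N$ and $\ker\pi$ are compact, compact subsets of
$\pi(L)$ have compact preimages in $L_0$, which gives (1).\qed

\section{Finite sets}

When $L$ is discrete, the sets $B(\rho)$ above are finite and can be described exactly.

\begin{lemma}\label{abelian}
Let $\pi$ be a unitary representation of a group such that $B(\frac14)$ is finite. Then
the operators in $\pi(B(\frac14))$ commute.
\end{lemma}
\bew For unitary $a,b$ and $[a,b]=aba^{-1}b^{-1}$ we have
\[\|[a,b]-1\|\le2\|a-1\|\,\|b-1\|.\]
Suppose the lemma fails. Choose $a,b\in\pi(B(\frac14))$ such that $c=[a,b]\ne1$ and
$\|c-1\|$ is minimal. Then $c\in\pi(B(\frac14))$ and
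$\|[a,c]-1\|\le\frac12\|c-1\|$, so $a$ commutes with $c$. Hence
$c^n=a^nba^{-n}b^{-1}$, and $\|c^n-1\|\le\frac12$ for all $n$. Thus $c=1$, a
contradiction.\qed

\begin{lemma}\label{prog}
In Theorem \ref{model}, suppose that $L$ is discrete. Put $H=\ker\pi$ and $B=B(d^{-4})$.
Then $\gen B/H$ is abelian and $B/H$ is a convex progression of rank $r=O(d)$. Moreover,
$B$ contains a coset progression $\{x_1^{n_1}\cdots x_r^{n_r}:|n_i|\le N_i\}H$, and is
covered by $d^{O(d)}$ left translates of it.
\end{lemma}
\bew The first assertion follows from Lemma \ref{abelian}. Let $W$ be the finite set of
principal logarithms of the operators in $\pi(B)$. These are commuting skew-adjoint
operators of norm at most $\delta=2\arcsin(d^{-4}/2)\le2d^{-4}$. Let $\Lambda$ be the
additive group generated by $W$, let $V$ be its real span, and put $r=\dim V$. We may
assume $r\ge1$, as otherwise $B=H$.

The exponential map is a homomorphism from $\Lambda$ to $\pi(\gen B)$. It maps the
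elements of norm at most $1$ injectively into the finite set $\pi(B(1))$. So $\Lambda$ is
a lattice in $V$. Moreover $W=\Lambda\cap C$, where $C$ is the ball of radius $\delta$ in
$V$. Thus $B/H$ is a convex progression of rank $r$.

\smallskip

Choose a prime $q$ with $d\le q\le2d$, and put $s=\min(r,\lfloor d^2\rfloor)$. Since $W$
generates $\Lambda$, it contains elements $v_1,\dots,v_s$ which are independent modulo
$q\Lambda$. The elements
\[a_1v_1+\dots+a_sv_s+qw\qquad(0\le a_i<q,\ w\in W)\]
are distinct, and have norm at most $q(s+1)\delta\le1$. Hence
$q^s\le|B(1)|/|B|\le M^2$, and $s=O(d)$. As $d$ is large, this forces $r=s$.

\smallskip

Let $\mu_1\le\dots\le\mu_r\le1$ be the successive minima of $C$ with respect to
$\Lambda$, attained by independent vectors $w_1,\dots,w_r\in\Lambda$. Put
\[P_t=\Bigl\{\sum_in_iw_i:n_i\in\mathbb Z,\ |n_i|\le\frac t{r\mu_i}\Bigr\}.\]
Then $P_{1/2}-P_{1/2}\subseteq P_1\subseteq W$ and $|P_{1/2}|\ge\prod_i(2r\mu_i)^{-1}$.
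The parallelepiped spanned by the $w_i$ lies in $rC$ and contains a fundamental domain
for $\Lambda$. By Minkowski's second theorem,
\[|W+P_{1/2}|\le|\Lambda\cap2C|\le(r+2)^r\,\frac{\mathrm{vol}\,C}{\det\Lambda}
\le\frac{(2r+4)^r}{\mu_1\cdots\mu_r}.\]
By Fact \ref{ruzsa}, at most $(2r(2r+4))^r$ translates of $P_1$ cover $W$. It remains to
choose $x_i\in B$ with $\pi(x_i)=e^{w_i}$.\qed

\smallskip

An approximately normal set may have infinitely many conjugates. The following lemma
allows us to reduce to the case where it does not.

\begin{fact}[Neumann's separation lemma \cite{Ne}]\label{neumann}
If a group acts on a set without finite orbits, and $U,V$ are finite subsets, then
$gU\cap V=\emptyset$ for some $g$.
\end{fact}

\par\noindent{\em Proof of Theorem \ref{main}: }
Let $F$ be the normal subgroup of $G$ consisting of the elements with finitely many
conjugates. Applying Fact \ref{neumann} to the conjugation action on $G\setminus F$, we
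find $g$ with
\[A^{-1}A\cap gAA^{-1}g^{-1}\subseteq F.\]
If $agb=a'gb'$ with $a,a',b,b'\in A$, then $a'^{-1}a=gb'b^{-1}g^{-1}$ lies in $F$. So each
element of $AgA$ has at most $\max_x|A\cap xF|$ representations as $agb$. Since
$|AgA|\le K|A|$, there is $x\in G$ such that
\[A_0=x^{-1}(A\cap xF)\subseteq F\]
has at least $|A|/K$ elements.

Let $L$ be the normal closure of $A_0$, with the discrete topology, and let $\Gamma$ be the
group of automorphisms of $L$ induced by conjugation in $G$. It acts faithfully on a finite
generating set of $L$, so it is finite. For every $g\in G$,
\[|A_0\,gA_0g^{-1}|\le|Agx^{-1}A|\le K^2|A_0|.\]
We may therefore apply Theorem \ref{model} and Lemma \ref{prog} to $A_0$, with $K^2$ in
place of $K$. The resulting $H$ and $B$ are $\Gamma$-invariant, hence invariant under
conjugation by $G$. They satisfy (2) and (3), and $|B|\le K^{O(\log\log K)}|A|$.

Finally, the set $A'\subseteq A_0$ has $|A'|\ge K^{-O(\log\log K)}|A|$ and
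$|AA'|\le|Ax^{-1}A|\le K|A|$. By Fact \ref{ruzsa}, $K^{O(\log\log K)}$ left translates of
$A'A'^{-1}\subseteq B$ cover $A$.\qed

\begin{cor}
Let $A$, $G$, $H$ and $M$ be as in Theorem \ref{main}.
\begin{enumerate}
\item If $G$ has exponent $q$, then $Mq^{O(\log K)}$ cosets of the normal subgroup $H$ cover
$A$, and $|H|\le M|A|$.
\item If $G$ is a non-abelian finite simple group, then $\min(|A|,|G|/|A|)\le M$.
\end{enumerate}
\end{cor}
\bew In (1), the abelian group $\gen B/H$ has $r$ generators, and so at most $q^r$ elements.
In (2), if $H=G$ then $|G|\le M|A|$. Otherwise $H=1$ and $\gen B$ is an abelian normal
subgroup, whence $B=\{1\}$ and $|A|\le M$.\qed

\smallskip

Lemmas \ref{bohr} and \ref{abelian} alone give a diameter bound in all finite groups. For
simple groups it is weaker than that of Liebeck and Shalev \cite{LS}, but it needs no
classification.

\begin{cor}
Let $S\ni1$ be a symmetric, conjugation-invariant generating set of a finite group $G$ of
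order at least $3$. Then $[G,G]\subseteq S^m$ for $m=\lceil400\log^2|G|\rceil$.
\end{cor}
\bew Apply Lemma \ref{bohr} with $L=G$, $D=\log|G|$ and $\rho=\frac14$. By Lemma
\ref{abelian}, $\pi(G)$ is abelian. So $[G,G]\subseteq\ker\pi\subseteq S^m$.\qed

\end{document}
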